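# On the expansion of the bulk correlations of random band matrices: the Andreev–Altshuler formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1995, Andreev and Altshuler predicted how the eigenvalue pair correlation of a disordered conductor departs from the sine-kernel law. The departure has order $g^{-2}$, where $g$ is the dimensionless conductance, and it involves the spectral determinant of the diffusion operator. We prove their formula for one-dimensional Gaussian block band matrices of order $N$ and band width $N^{1/2}\ll W\ll N^{3/4}$, for which $g\asymp W^2/N$. More generally, up to an error $O(N^\epsilon(g^{-3}+N^{-1}))$, all correlation functions are obtained from the sine kernel by an explicit *random* modification of the bulk scaling. Expanding this scaling gives the Kravtsov–Mirlin correction as a second derivative of the limit law. It also shows that $g^{-2}$ is the exact rate of convergence in bulk universality.

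## 1. Introduction

We start from the bulk scaling limit of random band matrices. Let $N=WL$, and split the indices $1,\dots,N$ into blocks of size $W$, labelled by $\alpha\in\mathbb Z/L\mathbb Z$. Let $H$ be Hermitian with independent centered Gaussian entries on and above the diagonal, real on the diagonal and circularly symmetric complex above it, such that
$$
\mathbb E|H_{ab}|^2=S_{ab}=W^{-1}B_{\alpha\beta},\qquad B_{\alpha\beta}=\tfrac13\mathbf 1_{|\alpha-\beta|\le1}\qquad(a\in\alpha,\ b\in\beta).
$$
Fix $E\in(-2,2)$. With the semicircle density $\rho_{\rm sc}$, put $\rho=\rho_{\rm sc}(E)$ and $\Delta=1/(N\rho)$. Let $R_k^N$ be the $k$-point correlation function of the unfolded eigenvalues
$$
\hat\lambda_j=N\int_E^{\lambda_j}\rho_{\rm sc}(\lambda)\,d\lambda .
$$
Yau and Yin [20] proved that, if $W\ge N^{1/2+c_0}$ for some $c_0>0$, then weakly
$$
R_k^N(x)\to R_k^\infty(x)=\det\left[\frac{\sin\pi(x_i-x_j)}{\pi(x_i-x_j)}\right]_{i,j=1}^k .\tag{1}
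$$
See [18] for an earlier result on $k=2$, and [9] for general band matrices.

Once such a limit is known, one asks for its first correction. At the hard edge of the Laguerre unitary ensemble, Edelman, Guionnet and Péché [6] conjectured that this correction is a derivative of the limit law. Bornemann [4] explained why: it can be absorbed into the scaling.

That is a mean-field situation. For systems with spatial structure, physics predicts a larger correction, caused by diffusion. In units of $\Delta$, the slow relaxation rates of diffusion along the ring of blocks are $gq^2$, $q\in\mathbb Z$. We write
$$
g=\frac{8\pi^3}{3}\rho^2\,\frac{W^2}{N},\qquad D(u)=\prod_{q\ne0}\Big(1+\frac{u^2}{q^4}\Big)^{-1}.
$$
Andreev and Altshuler [2] used the supersymmetric $\sigma$-model, which is expected to describe band matrices [12]. Their prediction, with $s=x-y$, reads
$$
R_2^N(x,y)\approx1+\frac1{2\pi^2}\operatorname{Re}\sum_{q\in\mathbb Z}\frac1{(gq^2-is)^2}+\frac{\cos2\pi s}{2\pi^2s^2}\,D(s/g).\tag{2}
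$$
For $s=O(g)$ this differs from (1) at order $g^{-2}$. The smooth part goes back to Altshuler and Shklovskii [1], and the case $s\ll g$ to Kravtsov and Mirlin [16].

We will prove (2) and extend it to all $k$. Let $\gamma$ be the smooth centered Gaussian process with $\gamma(0)=0$ and
$$
\mathbb E(\gamma(x)-\gamma(y))^2=-\frac1{2\pi^2}\log D\Big(\frac{x-y}g\Big);
$$
it is constructed in Section 2.5. Modify the scaling inside the sine by setting
$$
R_k^g(x)=\mathbb E\det\left[\frac{\sin\pi\big(x_i+\gamma(x_i)-x_j-\gamma(x_j)\big)}{\pi(x_i-x_j)}\right]_{i,j=1}^k,\tag{3}
$$
where the diagonal entries are $1+\gamma'(x_i)$.

**Theorem.** *Fix $E\in(-2,2)$, $k\ge1$, $c_0,T,\epsilon>0$ and $f_1,\dots,f_k\in C_c^\infty(\mathbb R)$. Uniformly for $N^{1/2+c_0}\le W\le N^{3/4}$ and $|s_1|,\dots,|s_k|\le Tg$,*
$$
\int_{\mathbb R^k}\prod_{j=1}^kf_j(x_j-s_j)\,\big(R_k^N(x)-R_k^g(x)\big)\,dx=O\big(N^\epsilon(g^{-3}+N^{-1})\big).\tag{4}
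$$

The test functions live on the scale of one eigenvalue spacing, so they resolve the oscillating term. No average over the energy is taken. The error is $o(g^{-2})$ whenever $W\le N^{3/4-c_0}$. Up to $N^{c_0}$, this is the whole range in which $g^{-2}$ exceeds $N^{-1}$, the size of the mean-field corrections. Section 3 shows that $R_2^g$ is exactly the right-hand side of (2).

*Remark.* Erdős and Knowles [7] proved Altshuler–Shklovskii formulas for band matrices on scales far above the eigenvalue spacing, where the oscillating term is invisible. Formula (2) was rederived by nonrigorous replica methods in [15]. We know of no earlier proof of it, or of the Kravtsov–Mirlin correction, for these matrices. For the localized and critical regimes, see [10, 13]. Real or non-Gaussian entries, higher dimensions and discontinuous test functions are not treated here.

## 2. A proof of the expansion

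We add to $H$ a GUE component that mixes slightly fewer than $g$ neighboring levels. Given $H$, the eigenvalues are then determinantal, and the kernel depends on $H$ only through a nearly Gaussian field. We average over this field and finally remove the GUE component by extrapolation.

### 2.1. Resolvent estimates

The assumption on $W$ gives
$$
g\asymp N/L^2,\qquad N^{2c_0}\lesssim g\lesssim N^{1/2}\le L^2 .\tag{5}
$$
For deterministic $a>0$, we write $Z\prec a$ if $\|Z\|_{L^q}\le C_{q,\epsilon'}N^{\epsilon'}a$ for all $q<\infty$ and $\epsilon'>0$, uniformly in the parameters that are not fixed. For polynomially bounded $Z$, this says that $|Z|\le N^{\epsilon'}a$ outside an event whose probability is smaller than any power of $N$. Such bounds survive maxima over polynomially many parameters and hence, by a net, over spectral parameters.

Let $G(\zeta)=(H-\zeta)^{-1}$. Let $m$ be the Stieltjes transform of $\rho_{\rm sc}$, so that $1+\zeta m+m^2=0$; at real points we take boundary values from above. Let $P_\alpha$ be $W^{-1}$ times the projection onto block $\alpha$, and put
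$$
A_\alpha=NP_\alpha-I,\qquad \operatorname{Av}_\alpha=L^{-1}\textstyle\sum_\alpha .
$$

We use two known results on $H$. First, let $\zeta_1,\zeta_2$ have real parts in a compact subset of $(-2,2)$, and let $|\operatorname{Im}\zeta_j|\asymp\eta$ with $N^{-1+\epsilon'}\le\eta\le L^{-2}$. Write $G_j=G(\zeta_j)$, $m_j=m(\zeta_j)$ and $\Theta^{ij}=(1-m_im_jB)^{-1}$. Then
$$
\operatorname{tr}G_1P_\alpha-m_1\prec(N\eta)^{-1},\tag{6a}
$$
$$
\operatorname{tr}G_1P_\alpha G_2P_\beta-W^{-1}m_1m_2\Theta^{12}_{\alpha\beta}\prec(N\eta)^{-2},\tag{6b}
$$
$$
\operatorname{tr}G_1P_{\alpha_1}G_1P_{\alpha_2}G_1P_{\alpha_3}-W^{-2}m_1^3\sum_\beta\prod_{j=1}^3\Theta^{11}_{\alpha_j\beta}\prec(N\eta)^{-3},\tag{6c}
$$
$$
\operatorname{tr}G_1A_\alpha G_2A_\alpha\prec N^2/g.\tag{6d}
$$
These are the averaged multi-resolvent local laws of Erdős and Riabov [9], specialized to the block model. The last one is their $\sqrt\eta$-rule for two traceless observables. For $\zeta_2\in\{\zeta_1,\bar\zeta_1\}$, the first three are due to Yau and Yin [20].

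The eigenvalues of $B$ are $B_q=(1+2\cos(2\pi q/L))/3\in[-1/3,1]$. Thus the symbol of $1-m_1^2B$ stays away from zero in a complex strip. The entries of $\Theta^{11}$ therefore decay exponentially, and $\|\Theta^{11}\|_{\infty\to\infty}=O(1)$.

Second, let $M_0$ be deterministic and Hermitian, and let $V_\alpha$ be independent $W\times W$ GUE matrices with entry variance $1/W$. By [17], Theorem 3, the number $\mathcal N$ of eigenvalues of $M_0+\bigoplus_\alpha V_\alpha$ in an interval of length $\ell$ satisfies
$$
\mathbb E\,\mathcal N(\mathcal N-1)\cdots(\mathcal N-n+1)\le(CN\ell)^n\qquad(n\ge1).
$$

### 2.2. Adding a GUE component

Let $V$ be an independent GUE matrix with entry variance $1/N$, and set
$$
H_t=\sqrt{1-t}\,H+\sqrt t\,V,\qquad F(M)=\sum_{i_1,\dots,i_k\ \mathrm{distinct}}\ \prod_{j=1}^kf_j\big(\hat\lambda_{i_j}(M)-s_j\big).
$$
The integral of $R_k^N$ in (4) is $\mathbb EF(H_0)$. We claim that, for every fixed $p$,
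$$
\frac{d^p}{dt^p}\mathbb EF(H_t)\prec(N/g)^p\qquad(0\le t\le L^{-2}).\tag{7}
$$

*Eigenvectors.* Choose $\kappa>0$ with $|E|+4\kappa<2$. Let $\psi_j$ be the eigenvectors of $H$, and call $j$ *near* if $|\lambda_j-E|\le3\kappa$. The numbers $A_\alpha^{jl}=\langle\psi_j,A_\alpha\psi_l\rangle$ satisfy
$$
A_\alpha^{jl}\prec g^{-1/2}\ \ (\text{both near}),\qquad
\operatorname{Av}_\alpha|A_\alpha^{jl}|^2\prec1\ \ (\text{one near}),\qquad
|A_\alpha^{jl}|\le L\ \ (\text{always}).\tag{8}
$$
For the first bound, use (6d) with $\eta=N^{-1+\epsilon'}$ and
$$
|A_\alpha^{jl}|^2\le4\eta^2\operatorname{tr}(\operatorname{Im}G_1\,A_\alpha\operatorname{Im}G_2\,A_\alpha),
$$
which holds when $\operatorname{Re}\zeta_1,\operatorname{Re}\zeta_2$ are within $\eta$ of $\lambda_j,\lambda_l$. For the second, let $l$ be near and $j\ne l$. Then $|A_\alpha^{jl}|^2\le\langle\psi_j,NP_\alpha\psi_j\rangle(1+A_\alpha^{ll})$, and $\operatorname{Av}_\alpha NP_\alpha=I$.

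Let $u,u'$ be unit eigenvectors of $H_t$, possibly equal, whose eigenvalues are within $2\kappa$ of $E$. Denote their coordinates in the basis $(\psi_j)$ by $u_j,u'_j$. If $H_tu=\lambda u$, then $\|(\sqrt{1-t}H-\lambda)u\|\le\sqrt t\|V\|$. Hence the squared mass of $u$ on the indices that are not near is $\prec t$, and likewise for $u'$.

Given $H$, the law of $H_t$ is invariant under conjugation by unitaries that are diagonal in the basis $(\psi_j)$. We may therefore multiply both $u_j$ and $u_j'$ by $e^{i\vartheta_j}$, with independent uniform phases $\vartheta_j$. By the Khintchine inequality for quadratic forms, the $L^q$ norm of $\langle u,A_\alpha u'\rangle$ with respect to these phases is at most
$$
\sum_j|u_ju_j'A_\alpha^{jj}|+C_q\Big(\sum_{j\ne l}|u_ju_l'A_\alpha^{jl}|^2\Big)^{1/2}.
$$
Square this, average over $\alpha$, and use (8) and (5). The result is
$$
\operatorname{Av}_\alpha|\langle u,A_\alpha u'\rangle|^2\prec g^{-1}+t+t^2L^2\lesssim g^{-1}.\tag{9}
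$$

*Traces.* The function $F$ is a polynomial in linear statistics $\operatorname{tr}f(M)$. Each $f$ satisfies $f^{(n)}=O(N^n)$ and is supported within $O(1/N)$ of one of $k$ points $E_j=E+O(L^{-2})$. The Helffer–Sjöstrand formula gives
$$
\operatorname{tr}f(M)=\frac1\pi\int\bar\partial\tilde f(\zeta)\operatorname{tr}(M-\zeta)^{-1}d^2\zeta,\qquad|\bar\partial\tilde f(\zeta)|\le C_nN(N|\operatorname{Im}\zeta|)^n,
$$
where $n$ is arbitrary and the integral is over $|\zeta-E_j|=O(1/N)$. It thus suffices to prove (7) for a product of factors $N^{-1}\operatorname{tr}(H_t-\zeta)^{-1}$. In doing so we may lose fixed powers of $(N|\operatorname{Im}\zeta|)^{-1}$.

Put $\Gamma=\sum_j|N(H_t-E_j)+i|^{-1}$. The counting bound of Section 2.1 applies to $H_t$ after conditioning and rescaling, so $\operatorname{tr}\Gamma\prec1$. Let $R$ range over the nonempty products of at most $k+2p$ normalized resolvents $|\operatorname{Im}\zeta|(H_t-\zeta)^{-1}$ at the given spectral parameters. Each satisfies $|R|\le C\Gamma$. We have
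$$
\operatorname{Av}_\alpha\Lambda_\alpha^2\prec g^{-1},\qquad\text{where}\quad\Lambda_\alpha=\|\Gamma^{1/2}A_\alpha\Gamma^{1/2}\|_{\rm HS}+\max_R|\operatorname{tr}RA_\alpha|.\tag{10}
$$
To bound the Hilbert–Schmidt norm, expand it in eigenvectors of $H_t$. Pairs of eigenvalues within $2\kappa$ of $E$ are covered by (9). The other pairs contribute at most $CN^{-1}L^2\operatorname{tr}\Gamma\prec g^{-1}$ to its square.

To bound the trace, write $R=R\chi+R(1-\chi)$. Here $\chi$ is a smooth cutoff that equals $1$ within $\kappa$ of $E$ and vanishes beyond $2\kappa$. The first part is covered by (9) and Cauchy–Schwarz. The second part has mean zero, because its mean does not depend on $\alpha$ and $\sum_\alpha A_\alpha=0$. As a function of $H_t$, it has Hilbert–Schmidt Lipschitz constant $O(\|A_\alpha\|_{\rm HS}/N)=O(W^{-1/2})$. The entries have variance $O(1/W)$, so Gaussian concentration shows that this part is $\prec W^{-1}$. This proves (10).

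*Derivatives.* Write $\partial_{ab}=\partial/\partial M_{ab}$. Gaussian interpolation gives $\frac{d^p}{dt^p}\mathbb EF(H_t)=\mathbb E[(-\mathcal L)^pF(H_t)]$, where
$$
\mathcal L=\frac12\sum_{a,b}\Big(S_{ab}-\frac1N\Big)\partial_{ab}\partial_{ba},\qquad
S_{ab}-\frac1N=\frac1{NL}\sum_{\alpha,\beta}B_{\alpha\beta}(A_\alpha)_{aa}(A_\beta)_{bb}.
$$
Each derivative replaces a resolvent by two resolvents with a matrix unit between them. The sum over $a,b$ then either joins two traces into $\operatorname{tr}(M_1A_\alpha M_2A_\beta)$, or splits one trace into $\operatorname{tr}(M_1A_\alpha)\operatorname{tr}(M_2A_\beta)$. The words $M_1,M_2$ begin and end with resolvents.

After normalization, every trace that has been affected is therefore of the form $\operatorname{tr}(R_1A_{\alpha_1}\cdots R_nA_{\alpha_n})$. It is bounded by $C\Lambda_{\alpha_1}\cdots\Lambda_{\alpha_n}$: for $n=1$ by definition, and for $n\ge2$ by writing $R_i=\Gamma^{1/2}R_i'\Gamma^{1/2}$ with $\|R_i'\|\le C$. The unaffected traces are $\prec1$.

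Up to the permitted losses, each application of $\mathcal L$ thus costs $N^{-1}$ from its coefficient, $N^2$ from the two new resolvents, and
$$
L^{-1}\sum_{\alpha,\beta}B_{\alpha\beta}\Lambda_\alpha\Lambda_\beta\le\operatorname{Av}_\alpha\Lambda_\alpha^2\prec g^{-1}.
$$
This proves (7).

### 2.3. Expansion of the kernel

Fix $\varepsilon\in(0,c_0/5)$ and an integer $p\ge1/\varepsilon$, and put
$$
t_1=gN^{-1-\varepsilon},\qquad t\in[t_1,pt_1],\qquad\nu=N\rho^2t\asymp gN^{-\varepsilon},\qquad r=\nu N^{-\varepsilon}.
$$
We write $Z=O_*(a)$ if $Z\prec N^{C\varepsilon}a$ with $C$ depending only on $k$. We use the linear coordinate $x=(\lambda-E)/\Delta$, in which the unfolding is $U(x)=N\int_E^{E+\Delta x}\rho_{\rm sc}$. All real points $x,y,x_j$ are $O(g)$, and
$$
x^\pm=x\pm i\pi\nu,\qquad s=x-y .
$$

Given $H$, the rescaled eigenvalues of $H_t$ form a determinantal process [5, 14] with kernel
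$$
K(x,y)=\frac1{(2\pi i)^2\nu}\oint dz\int dw\,\frac{e^{((w-y)^2-(z-x)^2)/2\nu}}{w-z}\,\frac{\mathcal P(w)}{\mathcal P(z)},\tag{11}
$$
where
$$
\mathcal P(z)=e^{-c_Ez}\prod_j(z-d_j),\qquad d_j=\frac{\sqrt{1-t}\,\lambda_j-E}\Delta+\nu c_E,\qquad c_E=\frac E{2\rho}.
$$
The $z$-contour encircles the $d_j$ counterclockwise, and $w$ runs up a vertical line to its right. Compared with the usual formula, we have shifted both variables by $\nu c_E$ and dropped the conjugation factor $e^{c_E(y-x)}$.

Define an analytic function $\delta$ off the real axis by
$$
\mathcal P(z)=e^{\mp i\pi z+\delta(z)}\quad(\pm\operatorname{Im}z>0),\qquad\delta(\bar z)=\overline{\delta(z)}.
$$
Put $\zeta(z)=(E+\Delta(z-\nu c_E))/\sqrt{1-t}$ and $\Delta_t=\Delta/\sqrt{1-t}$. Since $m(E)=\rho(i\pi-c_E)$, in the upper half-plane we have
$$
\delta'=\mu+Y,\qquad\mu(z)=\frac1\rho\Big(m(E)-\frac{m(\zeta(z))}{\sqrt{1-t}}\Big),\qquad Y(z)=-\Delta_t\operatorname{tr}\big(G(\zeta(z))-m(\zeta(z))\big).\tag{12}
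$$
Now $\sqrt{1-t}\,\zeta(x^+)=E+\Delta x+tm(E)$. For $E'$ in the bulk, the quadratic equation for $m$ gives
$$
m\big((E'+tm(E'))/\sqrt{1-t}\big)=\sqrt{1-t}\,m(E').
$$
Take $E'=E+\Delta x$ and use $tg/N=O(1/N)$. We obtain
$$
\mu(i\pi\nu)=0,\qquad\mu'=O(1/N),\qquad1-\pi^{-1}\operatorname{Im}\mu(x^+)=U'(x)+O(1/N).\tag{13}
$$
By (6a), outside an event whose probability is smaller than any power of $N$,
$$
|\delta'(z)|\le\frac1{2r}+\frac{C|z|}N\qquad(|\operatorname{Re}z|\le2cN,\ \ \nu\le|\operatorname{Im}z|\le6\nu),\tag{14}
$$
with a small constant $c>0$. For the rest of this subsection we assume (14). It gives $|\delta'(z)|\le1/r$ when $z=O(g)$.

*Contours.* Take the lines $\operatorname{Im}z=\pm\pi\nu$ as the $z$-contour, and move the $w$-line to $\operatorname{Re}w=y$. The residues at $w=z$ contribute
$$
\frac1{2\pi i\nu}\int_{y^-}^{y^+}e^{((z-y)^2-(z-x)^2)/2\nu}dz=e^{-s^2/2\nu}\,\frac{\sin\pi s}{\pi s}.
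$$
Completing the squares turns the remaining, absolutely convergent integral into
$$
\sum_{\sigma,\tau=\pm}\frac\sigma{2\pi i}e^{i\pi(\sigma x-\tau y)}\Big\langle\frac{e^{\delta(w)-\delta(z)}}{z-w}\mathbf 1_{\tau\operatorname{Im}w>0}\Big\rangle .
$$
Here $z=x^\sigma+\xi$ and $w=y^\tau+i\xi'$, and $\langle\cdot\rangle$ averages over independent $\xi,\xi'\sim\mathcal N(0,\nu)$.

We may restrict the average to $|\xi|,|\xi'|\le r$. For $r\le|\xi|\le cN$, (14) gives
$$
\operatorname{Re}\big(\delta(x^\sigma)-\delta(z)\big)\le\xi^2/4\nu .
$$
The same inequality holds for $|\xi|>cN$, since its left side is at most $|c_E\xi|+N\log(1+|\xi|/\nu)$.

On the vertical line, put $\ell(\eta)=-(\eta-\pi\nu)^2/2\nu+\operatorname{Re}\delta(y+i\eta)$. Then
$$
\ell'(\eta)/\eta=\sum_j|y+i\eta-d_j|^{-2}-1/\nu
$$
decreases for $\eta>0$. By (14), we have $\pm\ell'(\pi\nu\pm r)\le-r/2\nu$ and $\ell(\pi\nu\pm r)\le\ell(\pi\nu)-r^2/2\nu+1$. So $\ell$ increases up to $\pi\nu-r$ and decreases at least linearly beyond $\pi\nu+r$.

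Finally, $r^2/\nu\gtrsim N^{2c_0-3\varepsilon}$, whereas the conjugation factor
$$
J=\exp\operatorname{Re}\big(\delta(y^+)-\delta(x^+)\big)
$$
satisfies $|\log J|=O(N^{2\varepsilon})$. The restriction therefore changes $K/J$ by $O(e^{-N^{c_0}})$. We omit errors of this size.

Rotational symmetry gives $\langle(s+\xi-i\xi')^{-1}\rangle=(1-e^{-s^2/2\nu})/s$. Writing $\langle\cdot\rangle_r$ for the restricted average, we conclude that
$$
K(x,y)=\frac{\sin\pi s}{\pi s}+\sum_{\sigma,\tau}\frac\sigma{2\pi i}e^{i\pi(\sigma x-\tau y)}\langle Q_{\sigma\tau}\rangle_r,\qquad
Q_{\sigma\tau}(z,w)=\frac{e^{\delta(w)-\delta(z)}-\mathbf 1_{\sigma=\tau}}{z-w}.\tag{15}
$$

*Taylor expansion.* Suppose that $\sigma\ne\tau$ or $|s|\le5r$. Then $Q_{\sigma\tau}$ is analytic and $O(J/r)$ on the bidisc of radius $2r$ about $(x^\sigma,y^\tau)$. In the remaining case, the same is true of $Q_{\sigma\tau}+1/(z-w)$. In that case $1/(z-w)$ has Gaussian mean $1/s$ up to an omitted error, and it is annihilated by $\partial_z^2-\partial_w^2$. Odd moments vanish, so Cauchy's estimates give in all cases
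$$
\langle Q_{\sigma\tau}\rangle_r=\Big(Q_{\sigma\tau}+\frac\nu2(\partial_z^2-\partial_w^2)Q_{\sigma\tau}\Big)(x^\sigma,y^\tau)+O(J\nu^2r^{-5}).
$$
Set $\phi(x)=-\pi^{-1}\operatorname{Im}\delta(x^+)$ and $\theta(x)=x+\phi(x)$. Then (15) becomes
$$
J^{-1}K(x,y)=\hat K(x,y)+\sum_{\sigma,\tau}e^{i\pi(\sigma x-\tau y)}c_{\sigma\tau}(x,y)+O_*(g^{-3}),
$$
where $c_{\sigma\tau}(x,y)=\frac{\sigma\nu}{4\pi iJ}(\partial_z^2-\partial_w^2)Q_{\sigma\tau}(x^\sigma,y^\tau)$ and
$$
\begin{aligned}
\hat K(x,y)&=\sum_{\sigma,\tau}\frac\sigma{2\pi i}\,\frac{e^{i\pi(\sigma\theta(x)-\tau\theta(y))}}{x^\sigma-y^\tau}\\
&=\frac{\sin\pi(\theta(x)-\theta(y))}{\pi s}+\sum_\sigma\frac\sigma{2\pi i}\,\frac{e^{i\pi\sigma(\theta(x)+\theta(y))}}{s+2\pi i\sigma\nu}.
\end{aligned}\tag{16}
$$
The kernel $\hat K$ differs from the sine kernel by $O_*(g^{-1})$. Moreover,
$$
c_{\sigma\tau}=O_*(g^{-2}),\qquad c_{\sigma\tau}(x,y)-c_{\sigma\tau}(x,x)=O_*(|s|g^{-3}).
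$$
The first bound follows from Cauchy's estimates, as does the second for $|s|\le r$. For $|s|>r$, the second follows from the first.

Let $C_{ij}$ be the cofactors of the matrix in (1). A cycle that steps from $x_i$ to $x_j\ne x_i$ has another step of length at least $|x_i-x_j|/k$. Hence $C_{ij}=O((1+|x_i-x_j|)^{-1})$. The factor $J$ drops out of determinants, and we arrive at
$$
\det[K(x_i,x_j)]=\det[\hat K(x_i,x_j)]+\sum_{i,j,\sigma,\tau}C_{ij}e^{i\pi(\sigma x_i-\tau x_j)}c_{\sigma\tau}(x_i,x_i)+O_*(g^{-3}).\tag{17}
$$
Expanding $Q_{\sigma\sigma}$ at $z=w$ gives
$$
c_{\sigma\sigma}(x,x)=\frac{\sigma\nu}{2\pi i}\,\delta'(x^\sigma)\delta''(x^\sigma).
$$
The coefficient $c_{\sigma,-\sigma}(x,x)$ is $e^{2\pi i\sigma\phi(x)}$ times a polynomial in $\delta'(x^\pm)$ and $\delta''(x^\pm)$.

The function $F$ and the explicit terms on the right of (17) are bounded by a power of $N$ for every $H$. We may therefore take their expectations without regard to the event (14).

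### 2.4. The fluctuating field

In this subsection, $z$ and $w$ lie within distance $\nu$ of points of the form $x^\pm$. Evaluate $G$ and $m$ at $\zeta=\zeta(z)$, and put $v_\alpha=\operatorname{tr}GP_\alpha-m$. Let $\Psi(H)$ be smooth, with derivatives of polynomial growth. Gaussian integration by parts in $1+\zeta G_{aa}=\sum_bH_{ab}G_{ba}$ gives
$$
\mathbb E\big[((1-m^2B)v)_\alpha\Psi\big]=m\,\mathbb E\big[v_\alpha(Bv)_\alpha\Psi\big]-\frac mW\sum_{a\in\alpha}\sum_bS_{ab}\,\mathbb E[G_{ba}\partial_{ba}\Psi].\tag{18}
$$
Sum over $\alpha$ and use $m'=m^2/(1-m^2)$. This yields
$$
\mathbb E[Y(z)\Psi]=\mathbb E[\mathcal R_z\Psi]+\mathbb E[\mathcal V_z\Psi],\tag{19}
$$
with the random variable $\mathcal R_z$ and the first-order differential operator $\mathcal V_z$ given by
$$
\mathcal R_z=-\Delta_tW\frac{m'}m\sum_\alpha v_\alpha(Bv)_\alpha,\qquad\mathcal V_z=\Delta_t\frac{m'}m\sum_{a,b}S_{ab}G_{ba}\partial_{ba}.
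$$
Define a symmetric kernel $\mathcal C$ by $\mathcal C(z,w)=0$ if $z,w$ lie in the same half-plane, and by
$$
\mathcal C(z,w)=\sum_{q\in\mathbb Z}\frac1{(gq^2-i(z-w))^2}\qquad(\operatorname{Im}z>0>\operatorname{Im}w).
$$
We claim that
$$
\mathcal R_z\prec\nu^{-2},\qquad\mathbb E\mathcal R_z\prec\nu^{-3}+N^{-1},\qquad\mathcal V_zY(w)-\mathcal C(z,w)\prec\nu^{-3}.\tag{20}
$$

The first bound follows from (6a). For the second, take $\Psi=v_\beta$ in (18). The first term on the right is $\prec\nu^{-3}$. The second equals $m\sum_{\alpha'}B_{\alpha\alpha'}\mathbb E\operatorname{tr}GP_\alpha GP_\beta GP_{\alpha'}$, which is $\prec\nu^{-3}+W^{-2}$ by (6c). Inverting $1-m^2B$ gives $\mathbb Ev_\alpha v_\beta\prec\nu^{-3}+N^{-1}$, as required.

For the third bound, put $\tilde\zeta=\zeta(w)$. Then
$$
\mathcal V_zY(w)=\Delta_t^2\,\frac{m'}m\,\partial_{\tilde\zeta}\Big(W\sum_{\alpha,\beta}B_{\alpha\beta}\operatorname{tr}G(\zeta)P_\alpha G(\tilde\zeta)P_\beta\Big).
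$$
By (6b) and Cauchy's estimate, up to an error $\prec\nu^{-3}$ this equals
$$
\Delta_t^2\,m'(\zeta)m'(\tilde\zeta)\sum_{-L/2<q\le L/2}\frac{B_q}{(1-m(\zeta)m(\tilde\zeta)B_q)^2}.
$$
If $z,w$ lie in the same half-plane, this expression is $O(L/N^2)=O(\nu^{-3})$. Otherwise let $\operatorname{Im}z>0$. Both spectral parameters are $E+O(L^{-2})$, and at $E$ we have $|m|=1$ and $m'/m=i/(2\pi\rho)$. Consequently,
$$
m'(\zeta)m'(\tilde\zeta)=\frac{1+O(L^{-2})}{(2\pi\rho)^2},\qquad m(\zeta)m(\tilde\zeta)=1+\frac{i\Delta_t(z-w)}{2\pi\rho}\big(1+O(L^{-2})\big).
$$
By the definition of $g$,
$$
\frac{2\pi\rho}{\Delta_t}\big(1-m(\zeta)m(\tilde\zeta)B_q\big)=\big(gq^2-i(z-w)\big)\Big(1+O\Big(\frac{1+q^2}{L^2}\Big)\Big).
$$
The left side has modulus $\gtrsim gq^2+\nu$; for large $|q|$ this follows from $1-B_q\gtrsim q^2/L^2$. The difference from $\mathcal C(z,w)$ is thus at most
$$
C\sum_{q\in\mathbb Z}\frac{1+q^2}{L^2(gq^2+\nu)^2}=O(L^{-2}\nu^{-2})=O(\nu^{-3}).
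$$
This proves (20).

By (19), (20) and Cauchy's estimate, $\mathbb EY\prec\nu^{-2}$, $\mathbb EY'\prec\nu^{-3}$ and $\mathbb E[Y(z)Y'(z)]\prec\nu^{-4}$. Together with (13), these bounds give
$$
\mathbb Ec_{\sigma\sigma}(x,x)=O_*(g^{-3}+N^{-1}).\tag{21}
$$

### 2.5. Averaging the determinant

*The overall phase.* Let $\mathcal T$ be differentiation in the direction $\Delta_tI$, which shifts all the $d_j$ at unit speed. Then
$$
\mathcal T\phi=-1-\phi',\qquad\mathcal T\delta^{(j)}=-\delta^{(j+1)}\quad(j\ge1).
$$
Gaussian integration by parts gives $\mathbb E[\mathcal T\Psi]=\mathbb E[\omega\Psi]$ with $\omega=3W\Delta_t\operatorname{tr}H$. Here $\omega\prec L^{-1/2}$, and $\mathcal T\omega$ is a constant of size $O(1/L)$. For an integer $n\ne0$, it follows that
$$
\mathbb E[e^{2\pi in\phi(x)}Z]=\mathbb E[e^{2\pi in\phi(x)}Z_1],\qquad Z_1=\frac{\mathcal TZ-\omega Z}{2\pi in}-\phi'(x)Z .
$$
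Suppose that $\mathcal T^jZ=O_*(g^{-j})$ for $0\le j\le8$. Each use of this identity then gains a factor $O_*(g^{-1}+L^{-1/2})$. Since $L^{-4}\le1/N$, eight uses give
$$
\mathbb E[e^{2\pi in\phi(x)}Z]=O_*(g^{-3}+N^{-1}).\tag{22}
$$
In particular, this applies to $c_{\sigma,-\sigma}(x,x)$.

Introduce the scaled divided differences
$$
X_{ij}=g\int_0^1\phi'\big(x_j+u(x_i-x_j)\big)\,du=O_*(1).
$$
They satisfy $\mathcal T^lX_{ij}=O_*(g^{-l})$. With $s=x_i-x_j$, write the sine term of (16) as $\sin(\pi s(1+X_{ij}/g))/(\pi s)$. In the other two terms, substitute $\phi(x_i)=\phi(x_1)+(x_i-x_1)X_{i1}/g$. This gives
$$
\det[\hat K(x_i,x_j)]=\sum_{|n|\le k}e^{2\pi in\phi(x_1)}\Phi_n(X).
$$
The functions $\Phi_n$ are deterministic. Since $x_i=O(g)$, they and their derivatives are $O((1+|X|)^k)$. By (21) and (22), the right-hand side of (17) has expectation
$$
\mathbb E\Phi_0(X)+O_*(g^{-3}+N^{-1}).\tag{23}
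$$

*Gaussian replacement.* The function $\Phi_0$ obeys the stronger bounds
$$
|\nabla\Phi_0|\lesssim N^{2\varepsilon}g^{-1}(1+|X|)^k,\qquad|\nabla^2\Phi_0|\lesssim N^{2\varepsilon}g^{-2}(1+|X|)^k.\tag{24}
$$
Indeed, a term of $\Phi_0$ that contains a non-sine factor from (16) contains at least two. Each of them is $O(1/\nu)$, together with its derivatives. A sine factor is $O((1+|X|)/(1+|s|))$, and its first and second derivatives are $O(1/g)$ and $O(|s|/g^2)$. In a product of sine factors, the extra $|s|$ is cancelled by a second long step in the same cycle, as it was for the cofactors. This proves (24).

Let $Y^{\rm G}$ be the centered Gaussian analytic field with $Y^{\rm G}(\bar z)=\overline{Y^{\rm G}(z)}$ and $\mathbb EY^{\rm G}(z)Y^{\rm G}(w)=\mathcal C(z,w)$. With independent standard complex Brownian motions $\mathcal B_0,\mathcal B_1$, it is given in the upper half-plane by $Y^{\rm G}=Y_0+Y_1$, where
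$$
Y_0(z)=\int_0^\infty\sqrt u\,e^{iuz}\,d\mathcal B_0(u),\qquad Y_1(z)=\int_0^\infty\Big(u\sum_{q\ne0}e^{-gq^2u}\Big)^{1/2}e^{iuz}\,d\mathcal B_1(u).
$$
We take these independent of $H$. Write $X=X^\mu+X^Y$ according to (12). Let $X^{\rm G}$ be the analogue of $X^Y$ formed from $Y^{\rm G}$, and let $\Sigma$ be its covariance matrix.

By linearity, each component $X^Y_\iota$ satisfies an identity of the form (19). By (20),
$$
\mathcal R_\iota=O_*(g^{-1}),\qquad\mathbb E\mathcal R_\iota=O_*(g^{-2}+g/N),\qquad\mathcal V_\iota X^Y_{\iota'}-\Sigma_{\iota\iota'}=O_*(g^{-1}).
$$
Along $X(u)=X^\mu+\sqrt u\,X^Y+\sqrt{1-u}\,X^{\rm G}$, we have
$$
\frac d{du}\mathbb E\Phi_0(X(u))=\frac1{2\sqrt u}\sum_\iota\mathbb E[\mathcal R_\iota\,\partial_\iota\Phi_0]+\frac12\sum_{\iota,\iota'}\mathbb E\big[(\mathcal V_\iota X^Y_{\iota'}-\Sigma_{\iota\iota'})\,\partial_\iota\partial_{\iota'}\Phi_0\big].
$$
By (24), the second sum is $O_*(g^{-3})$. In the first sum, write $\partial_\iota\Phi_0(X(u))=\partial_\iota\Phi_0(0)+O_*(g^{-2})$ and use the bound on $\mathbb E\mathcal R_\iota$. Integrating over $u$ gives
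$$
\mathbb E\Phi_0(X)=\mathbb E\Phi_0(X^\mu+X^{\rm G})+O_*(g^{-3}+N^{-1}).\tag{25}
$$

*The mode $q=0$.* The average over $Y_0$ can be done exactly. Let $\delta_0$ be the primitive of $Y_0$ with $\delta_0(i\pi\nu)=i\vartheta$, where $\vartheta$ is an independent uniform angle, and extend it by reflection. For distinct nonreal points $z_1,\dots,z_k,w_1,\dots,w_k$,
$$
\det\Big[\frac1{z_i-w_j}\Big]\ \mathbb E\prod_je^{\delta_0(w_j)-\delta_0(z_j)}=\det\Big[\frac{\mathbf 1_{\operatorname{Im}z_i\operatorname{Im}w_j>0}}{z_i-w_j}\Big].\tag{26}
$$
To see this, note first that both sides vanish unless the upper half-plane contains equally many $z$'s and $w$'s. If it does, give the $w$'s charge $e=1$ and the $z$'s charge $e=-1$. Across the real axis, the covariance of $Y_0$ is $-\partial_a\partial_b\log(a-b)$. Hence the expectation equals
$$
\prod_{\operatorname{Im}a>0>\operatorname{Im}b}(a-b)^{-e_ae_b},
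$$
where $a,b$ run over the $2k$ points. By Cauchy's formula, the determinant on the left of (26) is $\pm\prod_{\{a,b\}}(a-b)^{e_ae_b}$. The factors that join the two half-planes cancel, which proves (26) up to a constant sign. Translating the upper points to $+i\infty$ shows that the sign is positive.

Let $\theta_1$ be a primitive of $1-\pi^{-1}\operatorname{Im}(\mu+Y_1)(x^+)$. Because $\vartheta$ is uniform, the Gaussian expectation in (25) is the limit, as $y_j\to x_j$, of
$$
\mathbb E\det\Big[\sum_{\sigma,\tau}\frac\sigma{2\pi i}\,e^{i\pi(\sigma\theta_1(x_i)-\tau\theta_1(y_j))}\,\frac{e^{\delta_0(y_j^\tau)-\delta_0(x_i^\sigma)}}{x_i^\sigma-y_j^\tau}\Big].
$$
Here the real parts of $\delta_0$ cancel in the limit, and the limit passes under the expectation by dominated convergence. Expand by multilinearity in rows and columns, apply (26), and sum again. Only the terms with $\sigma=\tau$ remain, so
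$$
\mathbb E\Phi_0(X^\mu+X^{\rm G})=\mathbb E\det\Big[\frac{\sin\pi(\theta_1(x_i)-\theta_1(x_j))}{\pi(x_i-x_j)}\Big].\tag{27}
$$

The integral defining $Y_1$ is analytic for $\operatorname{Im}z>-g/2$. For $h\ge0$, define $\gamma_h$ by $\gamma_h(0)=0$ and $\gamma_h'(x)=-\pi^{-1}\operatorname{Im}Y_1(x+ih/2)$. Then
$$
\begin{aligned}
\mathbb E\gamma_h'(x)\gamma_h'(y)&=\frac1{2\pi^2}\operatorname{Re}\sum_{q\ne0}\frac1{(gq^2+h-is)^2},\\
\mathbb E(\gamma_h(x)-\gamma_h(y))^2&=\frac1{2\pi^2}\sum_{q\ne0}\log\Big(1+\frac{s^2}{(gq^2+h)^2}\Big).
\end{aligned}\tag{28}
$$
In particular, $\gamma_0$ is the process $\gamma$ in (3). By (13), $\theta_1'=U'+\gamma_{2\pi\nu}'+O(1/N)$.

### 2.6. Removing the GUE component

Define
$$
\mathcal I(h)=\int\prod_jf_j(U(x_j)-s_j)\ \mathbb E\det\Big[\frac{\sin\pi\big((U+\gamma_h)(x_i)-(U+\gamma_h)(x_j)\big)}{\pi(x_i-x_j)}\Big]dx
$$
and $\mathcal E(t)=\mathbb EF(H_t)-\mathcal I(2\pi N\rho^2t)$. Equations (17), (23), (25) and (27) show that
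$$
\mathcal E(t)=O_*(g^{-3}+N^{-1})\qquad(t_1\le t\le pt_1).
$$

The determinant in $\mathcal I(h)$ is a smooth function of $g$ times the divided differences of $\gamma_h$. Its derivatives are polynomially bounded, uniformly in $N$. By (28), the covariance of these Gaussian variables has bounded derivatives of all orders with respect to $h/g$. Gaussian interpolation therefore gives $\mathcal I^{(p)}=O(g^{-p})$.

Together with (7), this yields $\mathcal E^{(p)}\prec(N/g)^p$ on $[0,pt_1]$. Hence
$$
\Big|\sum_{j=0}^p(-1)^j\binom pj\mathcal E(jt_1)\Big|\le t_1^p\sup|\mathcal E^{(p)}|\prec N^{-p\varepsilon}\le N^{-1}.
$$
Solving for the term $j=0$, we obtain
$$
\mathbb EF(H)=\mathcal I(0)+O_*(g^{-3}+N^{-1}).
$$

It remains to pass to the unfolded variables. For $x,y=O(g)$, scaling gives $\gamma^{(n)}\prec g^{-n}$. Also $U'(x)-1=O(g/N)$ and $U(x)-x=O(g^2/N)$. Therefore
$$
(\gamma\circ U-\gamma)'\prec N^{-1},\qquad\frac{\sqrt{U'(x)U'(y)}\,(x-y)}{U(x)-U(y)}=1+O(g^2/N^2)=1+O(N^{-1}).
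$$
For the second estimate, note that the quotient is a smooth symmetric function of $(\Delta x,\Delta y)$ that equals $1$ on the diagonal.

Up to an error $\prec N^{-1}$, the expected determinant in $\mathcal I(0)$ thus equals $R_k^g(U(x_1),\dots,U(x_k))\prod_jU'(x_j)$. Changing variables gives (4), with $N^{C\varepsilon}$ in place of $N^\epsilon$. Since $C$ depends only on $k$ and $\varepsilon$ is arbitrarily small, the theorem follows. $\square$

*Remark.* Quantum unique ergodicity was used to bound the first derivative of $\mathbb EF(H_t)$ in [19, 20]. Here all derivatives are bounded at the natural time scale $g/N$, which permits Richardson extrapolation; this takes the place of the reverse heat flow of [8]. The saddle-point treatment of (11) follows [5, 14], and (26) is a form of the boson–fermion correspondence. The idea that oscillating correlations arise from a smooth fluctuating counting function is familiar in physics, notably from Bogomolny and Keating [3]. Stating the result as a modified scaling was suggested by [4].

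## 3. Relation to the Andreev–Altshuler and Kravtsov–Mirlin formulas

For $k=2$ and $s=x-y$, definition (3) reads
$$
R_2^g(x,y)=1+\mathbb E\gamma'(x)\gamma'(y)-\frac{1-\mathbb E\cos2\pi\big(s+\gamma(x)-\gamma(y)\big)}{2\pi^2s^2}.
$$
By (28), the expected cosine is $D(s/g)\cos2\pi s$, and $\mathbb E\gamma'(x)\gamma'(y)$ supplies the terms $q\ne0$ of the sum in (2). The remaining term $-1/(2\pi^2s^2)$ is the term $q=0$. So $R_2^g$ is exactly the Andreev–Altshuler expression. Euler's product for the sine gives its damping factor in closed form:
$$
D(u)=\left(\frac{2\pi^2|u|}{\cosh(\pi\sqrt{2|u|})-\cos(\pi\sqrt{2|u|})}\right)^2 .
$$

Now let $x_1,\dots,x_k$ stay bounded, and put $a=1+\gamma'(0)$. By (28), $a$ is Gaussian with mean $1$ and variance
$$
\frac1{2\pi^2g^2}\sum_{q\ne0}q^{-4}=\frac{\pi^2}{90g^2}.
$$
In every $L^q$ norm,
$$
x+\gamma(x)-y-\gamma(y)=(x-y)\Big(a+\tfrac12(x+y)\gamma''(0)+O(g^{-3})\Big).
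$$
The variable $\gamma''(0)$ is centered and of order $g^{-2}$, so it contributes only $O(g^{-3})$ to (3). Thus
$$
R_k^g(x)=\mathbb E\big[a^kR_k^\infty(ax)\big]+O(g^{-3}).
$$
Locally, the spectrum therefore looks like a sine process with a random density. Expanding at $a=1$ and applying the theorem, we get, in the weak sense of (4),
$$
R_k^N(x)=R_k^\infty(x)+\frac{\pi^2}{180g^2}\,\frac{d^2}{da^2}\Big[a^kR_k^\infty(ax)\Big]_{a=1}+O\big(N^\epsilon(g^{-3}+N^{-1})\big).\tag{29}
$$
For $k=2$, the correction is
$$
\frac{\pi^2}{45g^2}\sin^2\pi s,
$$
as predicted by Kravtsov and Mirlin [16].

For $N^{1/2+c_0}\le W\le N^{3/4-c_0}$, the rate of convergence of the pair correlation in (1) is therefore exactly $g^{-2}\asymp N^2/W^4$. In contrast to the hard edge [4], no deterministic dilation improves the rate for all $k$. The case $k=1$ of (29) forces such a dilation to be $1+o(g^{-2})$, and this leaves the correction for $k=2$ unchanged.

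*Remark.* Forrester and Shen [11] found the same second-derivative structure in the $n^{-2}$ correction for circular ensembles of order $n$. For the circular unitary ensemble, the correction to the pair correlation is $-\sin^2(\pi s)/(3n^2)$. For band matrices the sign is the opposite one, because the coefficient in (29) is half a variance.
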